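\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Roman{thmI}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sT}{\mathcal T}
\newcommand{\arr}{\longrightarrow}
\DeclareMathOperator{\Hl}{H}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Fibrations onto Fermat surfaces]{Fibrations onto Fermat surfaces and\\ subadditivity of Kodaira dimension}
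\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in positive characteristic every threefold has a smooth projective model which is fibered over a surface of general type, the generic fiber being a regular curve with ample canonical sheaf. As a consequence Iitaka's subadditivity of Kodaira dimension fails for threefolds, and for fibrations in curves, in every positive characteristic. Three is the smallest dimension in which this can happen.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field and let $f\colon V\arr Y$ be a fibration, that is a map with $f_*\sO_V=\sO_Y$, between smooth projective varieties of dimensions $n$ and $m$. The generic fiber $V_\eta$ is a regular projective variety over $k(Y)$, and we denote by $\kappa(V_\eta)$ the Iitaka dimension of its canonical sheaf. The subadditivity problem of Iitaka asks whether
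\begin{equation}\tag{$C_{n,m}$}
\kappa(V)\geq \kappa(Y)+\kappa(V_\eta).
\end{equation}
In characteristic $0$ Viehweg proved this inequality when the fibers are curves \cite{V1} and when $Y$ is of general type \cite{V2}.

Assume from now on that $k$ has characteristic $p>0$. Chen and Zhang proved $C_{2,1}$ in \cite{CZ}. They also proved $C_{n,n-1}$ for separable fibrations, with the normalization of the geometric generic fiber in place of $V_\eta$. For threefolds and $p>5$ the inequality holds if $V_\eta$ is smooth \cite{EZ}, and further cases, including inseparable fibrations over a base of maximal Albanese dimension, are treated in \cite{Zh}. On the other hand Cascini, Ejiri, Koll\'ar and Zhang constructed in \cite{CEKZ} counterexamples in each characteristic, starting from Tango--Raynaud surfaces. The dimension of those examples grows with $p$. As far as we know it has remained open whether subadditivity holds for all fibrations of threefolds, whether it holds for all fibrations in curves, and whether it holds in a given dimension once $p$ is large.

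The answer to the three questions is negative. In fact the inequality fails on some model of every threefold which is not of general type.

\begin{thmI}[\ref{main}, \ref{all dimensions}]\label{I}
Let $q\geq 4$ be a power of $p$ and let $X\subseteq \PP^3$ be the Fermat surface of degree $q+1$, whose canonical sheaf is ample. Every variety of dimension three over $k$ is birational to a smooth projective variety $V$ admitting a fibration $V\arr X$ whose generic fiber has ample canonical sheaf.

Moreover $C_{n,m}$ fails over $k$ for all pairs $(n,m)$ with $2\leq m<n$.
\end{thmI}

The right hand side of $C_{3,2}$ is here equal to $3$, while $V$ can be rational, or birational to an abelian variety. In the second case $\kappa(V)=0$ and $V$ is not uniruled, and the inequality is still false if we replace $V_\eta$ by the normalization of the reduced geometric generic fiber (see \ref{abelian}). Thus separability cannot be removed from the theorem of Chen and Zhang. Our fibrations are inseparable, and we prove nothing about subadditivity for fibrations with smooth or geometrically reduced generic fiber.

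Theorem \ref{I} rests on a statement about fields. By the theorem of Castelnuovo and Zariski a subfield $L$ of $k(t_1,\dots,t_N)$ of transcendence degree two over $k$ is rational, provided that $k(t_1,\dots,t_N)/L$ is separable. Zariski showed that some hypothesis is needed \cite{Za}, and Shioda proved that the Fermat surfaces of degree $q+1$ are unirational \cite{Sh}. The extensions in those examples are finite, so the pathology disappears when $L$ is replaced by its algebraic closure in the bigger field. We show that this is not always so.

\begin{thmI}[\ref{closed}, \ref{every field}]\label{II}
Let $q>1$ be a power of $p$, let $d\geq 2$ and let $X\subseteq\PP^{d+1}$ be the Fermat hypersurface of degree $q+1$. Every finitely generated extension of $k$ of transcendence degree at least $2d-1$ contains a copy of $k(X)$ which is algebraically closed in it. In particular the function field of a surface of general type can be algebraically closed in $k(t_1,t_2,t_3)$.
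\end{thmI}

Of the two conditions in Castelnuovo's rationality criterion, it is only the one on the plurigenera which is lost.

\begin{thmI}[\ref{restrictions}]\label{III}
Let $Y$ be a smooth projective surface whose function field is algebraically closed in $k(t_1,\dots,t_N)$. Then all torsors over $Y$ under finite $k$-group schemes are trivial, $\Hl^1(Y,\sO_Y)=0$ and $\Hl^0(Y,\Sym^j\Omega_Y)=0$ for all $j>0$.
\end{thmI}

The construction is the following. We let a point $x$ move on $X$ along Shioda's purely inseparable parametrization, and a second point $y$ move on the section of $X$ by the tangent hyperplane at $x$. This section is rational, so the pairs $(x,y)$ form a rational variety, and the fibration is $(x,y)\longmapsto y$. Its differential has corank one. The key fact is that the image of the differential is a hyperplane of the tangent space at $y$ which \emph{moves} with $x$, and this prevents the map from factoring through an inseparable cover of $X$. The use of residual points of tangent lines is classical for cubic hypersurfaces, and for the hypersurfaces considered here it appears in Cheng's treatment of their unirationality \cite{Ch}. The geometry recalled in \S\ref{hermitian} is known from \cite{Sh} and \cite{Ch}, and we include the short proofs.

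The paper is divided as follows. The first section contains the facts on Fermat hypersurfaces that we need. In section two we prove Theorem \ref{II} for rational function fields, and in section three we pass to arbitrary function fields. In section four we bound the canonical degree of the generic fiber and deduce Theorem \ref{I}. The last section is devoted to Theorem \ref{III}.

\section*{Notations and Conventions}

We fix an algebraically closed field $k$ of characteristic $p>0$ and a power $q>1$ of $p$. Fields contain $k$, and varieties are integral. We write $\Omega_K$ for $\Omega_{K/k}$. If $K/k$ is finitely generated and $g\in K$, then $dg=0$ if and only if $g\in K^p$. If $x$ is a point of a projective space with values in a field, then $k(x)$ is the field generated by the ratios of its coordinates. We use the same letter for $x$ and for a vector representing it.

Given a vector $v$ we denote by $v^{(q)}$ the vector of the $q$-th powers of its coordinates. Over an algebraically closed field we denote by $v'$ the vector of their $q^2$-th roots, and we set $S'=\{v'\mid v\in S\}$ for a linear subspace $S$.

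Besides Zariski--Nagata purity and the simple connectedness of projective spaces, the only substantial result we use is resolution of singularities in dimension three \cite{CP}: a projective variety of dimension three over $k$ is the target of a birational morphism from a smooth projective variety.

\section{Fermat hypersurfaces and their tangent sections}\label{hermitian}

\begin{defn}\label{form}
Let $d\geq 2$. For vectors $u=(u_0,\dots,u_{d+1})$ and $v=(v_0,\dots,v_{d+1})$ we set
\[
\beta(u,v)=u_0v_2^q+u_2v_0^q+u_1v_3^q+u_3v_1^q+\sum_{i\geq 4}u_iv_i^q.
\]
We denote by $X\subseteq \PP^{d+1}$ the hypersurface $\beta(u,u)=0$. A point $x$ of $X$ with values in a field is called \emph{generic} if $\trdeg_k k(x)=d$. For any point $x$ of $X$ we set
\[
T_x=\{v\mid \beta(v,x)=0\},
\]
and we denote by $\PP(T_x)$ the corresponding hyperplane of $\PP^{d+1}$.
\end{defn}

\begin{rmk}\label{basic}
The restriction of $\beta$ to $\F_{q^2}^{d+2}$ is a nondegenerate Hermitian form, so it has an orthonormal basis. Hence $X$ is projectively equivalent to the Fermat hypersurface of degree $q+1$. In particular it is smooth and integral, with canonical sheaf $\sO_X(q-d-1)$. The hyperplane $\PP(T_x)$ is tangent to $X$ at $x$. The matrix of $\beta$ is symmetric and has entries in $\F_p$, so over an algebraically closed field we have
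\begin{equation}\label{symmetry}
\beta(u,v)=\beta(v,u')^q.
\end{equation}
If $x$ is a generic point of $X$ then so is $x'$.
\end{rmk}

\begin{lem}\label{tangent section}
Let $R$ be a field and let $x\in X(R)$ be generic. Then $X_R\cap \PP(T_x)$ is a geometrically integral hypersurface of degree $q+1$ in $\PP(T_x)\simeq\PP^d_R$, and the projection from $x$ maps it birationally onto $\PP^{d-1}_R$.
\end{lem}
\begin{proof}
Write $T_x=Rx\oplus U$. Since $\beta(x,x)=\beta(v,x)=0$ for $v\in U$, the equation of the section is
\[
\beta(\lambda x+v,\lambda x+v)=\lambda\beta(x,v)+\beta(v,v).
\]
It is therefore enough to prove that the polynomial $\beta(x,v)$ on $U$ is nonzero and prime to $\beta(v,v)$, and for this we can assume $R$ algebraically closed. By \eqref{symmetry} we have $\beta(x,v)=\ell(v)^q$, where $\ell=\beta(-,x')$. The points $x$ and $x'$ are distinct because $x$ is generic, so $\ell$ is not zero on $T_x$. As $\ell(x)=0$, it is not zero on $U$.

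Suppose that $\ell$ divides $\beta(v,v)$. Then $\beta(w,w)=0$ for all $w$ in the subspace $S=T_x\cap \Ker\ell$, which has dimension $d$ and contains $x$. For $u,w\in S$ we get $\lambda\beta(u,w)+\lambda^q\beta(w,u)=0$ for all $\lambda\in R$, and thus $\beta(S,S)=0$. By \eqref{symmetry} also $\beta(S,S')=0$. The space of vectors $w$ with $\beta(S,w)=0$ has dimension $2$ and contains $S$ and $S'$. It follows that $d=2$ and $S=S'$. But then $S$ is a proper subspace defined over $\F_{q^2}$, and it cannot contain a generic point of $X$.
\end{proof}

\begin{lem}\label{Shioda}
Let $x=(1,x_1,\dots,x_{d+1})\in X(k(X))$ be the tautological point and set
\[
r=x_1^{1/q},\qquad t=x_2+rx_3,\qquad R=k(X)(r).
\]
Then $R=k(r,t,x_4,\dots,x_{d+1})$. In particular $R$ is purely inseparable over $k(X)$ and purely transcendental over $k$.
\end{lem}
\begin{proof}
We have $t^q=x_2^q+x_1x_3^q$, so the equation $\beta(x,x)=0$ reads
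\[
t^q+t+(r^{q^2}-r)x_3+\sum_{i\geq 4}x_i^{q+1}=0.
\]
Since $r$ is not constant we can solve it for $x_3$. Then $x_2=t-rx_3$ and $x_1=r^q$. So $R$, which has transcendence degree $d$, is generated by the $d$ elements in the statement.
\end{proof}

\section{An algebraically closed subfield of a rational function field}

\begin{defn}\label{the fields}
With $x$ and $R$ as in \ref{Shioda}, we denote by $K$ the function field of $X_R\cap\PP(T_x)$ and by $y\in X(K)$ the tautological point of this section. We set $L=k(y)\subseteq K$.
\end{defn}

By construction $K=R(y)$ and $\beta(y,x)=0$, and $K$ is purely inseparable over $k(x,y)$. By \ref{tangent section} the extension $K/R$ is purely transcendental of degree $d-1$. So $K/k$ is purely transcendental of degree $2d-1$ by \ref{Shioda}.

The goal of this section is the following result.

\begin{thm}\label{closed}
The point $y$ is generic, so that $L\simeq k(X)$. The field $L$ is algebraically closed in $K$, and $K/L$ is not separable.
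\end{thm}

We denote by $Z\subseteq X_L$ the closed subscheme defined by $\beta(y,u)=0$, where $u$ are the coordinates of $\PP^{d+1}$. Thus $x\in Z(K)$.

\begin{lem}\label{fiber}
The point $y$ is generic. The support of $Z_{\overline L}$ is an integral hypersurface of degree $q+1$ in a hyperplane of $\PP^{d+1}_{\overline L}$, and $x$ lies over the generic point of $Z$. In particular $L$ is separably closed in $K$.
\end{lem}
\begin{proof}
By \eqref{symmetry} the support of $Z_{\overline L}$ is the hyperplane section $X_{\overline L}\cap\PP(T_{y'})$, so $\dim Z=d-1$. In the equality
\[
2d-1=\trdeg_k k(x,y)=\trdeg_k L+\trdeg_L L(x)
\]
the two summands are at most $d$ and $d-1$, and hence they are equal to $d$ and $d-1$. So $y$ and $y'$ are generic, and the claim on the support follows from \ref{tangent section}. Moreover $L(x)$ is the residue field of the generic point of $Z$. As $Z$ is geometrically irreducible over $L$, the field $L$ is separably closed in $L(x)$, and therefore in its purely inseparable extension $K$.
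\end{proof}

We now normalize $y$ by $y_0=1$. A linear form $\lambda$ on $L^{d+2}$ with $\lambda(y)=0$ defines the differential $\lambda(dy)\in\Omega_L$, where $dy=(0,dy_1,\dots,dy_{d+1})$. By the conormal sequence of $X\subseteq\PP^{d+1}$ this gives an isomorphism
\begin{equation}\label{cotangent}
\{\lambda\in (L^{d+2})^\vee\mid \lambda(y)=0\}\,/\,L\cdot\beta(-,y)\ \simeq\ \Omega_L.
\end{equation}
Replacing $L$ by $K$ on the left hand side we obtain $\Omega_L\otimes_LK$.

\begin{lem}\label{kernel}
The kernel of $\rho\colon\Omega_L\otimes_LK\arr\Omega_K$ has dimension one and it is generated by the class of $\beta(-,x)$.
\end{lem}
\begin{proof}
The form $\beta(-,x)$ vanishes at $y$. Its class is not zero, because $y$ is not defined over $R$ and so $y\neq x$. The coefficients of this form are $p$-th powers in $K$, so differentiating $\beta(y,x)=0$ we find $\beta(dy,x)=0$ in $\Omega_K$. Hence the class lies in $\Ker\rho$. On the other hand, since $K=R(y)$, the composition of $\rho$ with $\Omega_K\arr\Omega_{K/R}$ is surjective. So $\rho$ has rank at least $d-1$.
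\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
The first claim is part of \ref{fiber}, and $K/L$ is not separable because $\rho$ is not injective. Suppose that $L$ is not algebraically closed in $K$. By \ref{fiber} there exists $g\in L\setminus L^p$ which is a $p$-th power in $K$. Then $dg$ is a nonzero element of $\Omega_L$ with $\rho(dg)=0$. Let $\lambda\in(L^{d+2})^\vee$ represent $dg$ in \eqref{cotangent}. From \ref{kernel} we get
\[
\beta(-,x)\in K\cdot\lambda+K\cdot\beta(-,y).
\]
The forms $\lambda$ and $\beta(-,y)$ have coefficients in $L$, while the coefficients of $\beta(-,x)$ are the coordinates of $x^{(q)}$ in a different order. So $x^{(q)}$ lies on a line of $\PP^{d+1}$ defined over $L$. In other words there are independent linear forms $\mu_1,\dots,\mu_d$ over $L$ with $\mu_i(x^{(q)})=0$.

By \ref{fiber} the equations $\mu_i(u^{(q)})=0$ hold at the generic point of $Z$, and thus on the whole support of $Z_{\overline L}$. Over $\overline L$ they are the $q$-th powers of the equations of a line. This is a contradiction, because an integral hypersurface of degree $q+1$ in $\PP^d$, where $d\geq2$, is not contained in a line.
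\end{proof}

\section{Passage to arbitrary function fields}

\begin{prop}\label{transfer}
Let $K=k(t_1,\dots,t_N)$ and let $L\neq K$ be a subfield which is algebraically closed in $K$. If $M/k$ is finitely generated of transcendence degree $N$, then there is a $k$-embedding $K\subseteq M$ such that $M/K$ is finite and separable and $L$ is algebraically closed in $M$.
\end{prop}
\begin{proof}
Set $m=\trdeg_kL$, so that $m<N$. The inclusion $L\subseteq K$ comes from a flat map $f\colon U\arr Y$, where $U\subseteq\PP^N$ is open and $Y$ is a variety with function field $L$. The nonempty fibers of $f$ have pure dimension $N-m$. Let us call a prime divisor $D\subseteq\PP^N$ \emph{horizontal} if $D\cap U$ dominates $Y$, that is if its local ring in $K$ contains $L$.

We claim that, given a prime divisor $D$, the translate $gD$ is horizontal for all $g$ in a dense open subset of $G=\PGL_{N+1}$. Consider the map
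\[
\{(g,z)\in G\times D\mid gz\in U\}\arr G\times Y,\qquad (g,z)\longmapsto (g,f(gz)).
\]
The set $W$ of points at which the fiber has dimension at most $N-m-1$ is open. To see that it is not empty, let $\Gamma$ be a nonempty closed fiber of $f$ with its reduced structure, and pick smooth closed points $w\in\Gamma$ and $z\in D$. There exists $g\in G(k)$ such that $gz=w$ and the tangent space of $gD$ at $w$ does not contain that of $\Gamma$. Then $(g,z)\in W$. The image of $W$ in $G$ is thus open and dense. For $g$ in this image $f(gD\cap U)$ has dimension at least $(N-1)-(N-m-1)=m$, which proves the claim.

A separating transcendence basis of $M/k$ yields a finite separable map $\pi\colon P\arr\PP^N$, where $P$ is normal with function field $M$. It is branched along finitely many prime divisors. Replacing $\pi$ by $g\pi$ for a general $g\in G(k)$, we can assume that they are all horizontal. We use this map to embed $K$ in $M$.

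Let $L_1\subseteq M$ be a finite separable extension of $L$. Since $L$ is algebraically closed in $K$, the ring $K_1=K\otimes_LL_1$ is a field, and so a subfield of $M$. The extension $K_1/K$ is unramified along each horizontal divisor $D$, because $\sO_{\PP^N,D}\otimes_LL_1$ is finite and \'etale over $\sO_{\PP^N,D}$. It is unramified along the other divisors because $M/K$ is so. By purity the normalization of $\PP^N$ in $K_1$ is \'etale over $\PP^N$. Hence $K_1=K$ and $L_1=L$.

Finally an element of $M$ which is purely inseparable over $L$ lies in $K$, because $M/K$ is separable, and therefore it lies in $L$.
\end{proof}

\begin{cor}\label{every field}
Let $M/k$ be finitely generated of transcendence degree $N\geq 2d-1$. Then $M$ has a subfield which is $k$-isomorphic to $k(X)$ and algebraically closed in $M$.
\end{cor}
\begin{proof}
With the notation of \ref{the fields}, the field $L$ is algebraically closed in $K$ by \ref{closed}, and hence in any purely transcendental extension of $K$. Apply \ref{transfer} to such an extension of transcendence degree $N$ over $k$.
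\end{proof}

\section{The canonical sheaf of the generic fiber}

In this section $d=2$, so that $X$ is a surface and $\omega_X=\sO_X(q-3)$.

\begin{thm}\label{main}
Assume $q\geq4$ and let $M/k$ be finitely generated of transcendence degree $3$. Then there exist a smooth projective threefold $V$ with function field $M$ and a fibration $V\arr X$ whose generic fiber is a regular curve with ample canonical sheaf.
\end{thm}

We first fix the model. Let $L\subseteq K$ be as in \ref{the fields} and choose an embedding $K\subseteq M$ as in \ref{transfer}. The points $x,y\in X(M)$ and the function $r\in M$ define a rational map from any projective model of $M$ to $X\times X\times\PP^1$. Resolving the singularities of its graph we obtain a smooth projective model $V$ of $M$ with morphisms
\[
x,y\colon V\arr X,\qquad r\colon V\arr\PP^1.
\]
Set $A=x^*\sO(1)$, $B=y^*\sO(1)$ and $F=r^*\sO(1)$. From now on we use homogeneous coordinates. Thus $x_0,\dots,x_3$ are sections generating $A$, the $y_i$ generate $B$, and $r_0,r_1$ generate $F$. The functions of \ref{Shioda} satisfy
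\[
r=r_1/r_0,\qquad r^q=x_1/x_0,\qquad t=(x_2+rx_3)/x_0.
\]

\begin{lem}\label{one form}
The sheaf $\Omega_V\otimes A^{1-q}\otimes B^2$ has a global section $\theta$ whose image in $\Omega_{M/R}$, at the generic point of $V$, is not zero.
\end{lem}
\begin{proof}
On an affine open subset where $A$ and $B$ are trivialized, $x$ and $y$ become nowhere vanishing sections of $\sO_V^4$. The map $\beta(-,x)\colon\sO_V^4\arr\sO_V$ is surjective. Its kernel $\sT$ has rank $3$ and contains $x$ and $y$. Differentiating $\beta(y,x)=0$ we see that $dy$ is a section of $\sT\otimes\Omega_V$. Choose a section $e$ of $\sO_V^4$ with $\beta(e,x)=1$ and set
\[
\theta=\det(x,y,dy,e).
\]
This is a regular $1$-form. It does not depend on $e$, because the determinant of four sections of $\sT$ is zero. A change of trivializations replaces $x$ and $y$ by $ax$ and $by$, where $a,b$ are units. Then $e$ can be replaced by $a^{-q}e$, and $\theta$ is multiplied by $a^{1-q}b^2$. Hence the local forms glue to a section of the sheaf in the statement.

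For the last claim represent $x$ by a vector over $R$ and complete it to a basis $x,v_1,v_2$ of $T_x$ over $R$. By \ref{tangent section} we have $y=\lambda x+\mu(v_1+zv_2)$, where $\lambda,\mu,z\in K$, $\mu\neq0$ and $K=R(z)$. The image of $\theta$ in $\Omega_{M/R}$ is then
\[
\mu^2\det(x,v_1,v_2,e)\,dz.
\]
The determinant is not zero because $e\notin T_x$, and $dz\neq0$ because $M/K$ is finite and separable.
\end{proof}

\begin{lem}\label{effective}
The line bundles $\omega_V\otimes A^{3-q}\otimes B^2\otimes F^3$ and $A\otimes F^{-q}$ have nonzero global sections.
\end{lem}
\begin{proof}
We have $dr\wedge dt=dr\wedge\bigl(d(x_2/x_0)+r\,d(x_3/x_0)\bigr)$. Therefore
\[
\sigma=r_0^3x_0^2\,dr\wedge dt=(r_0dr_1-r_1dr_0)\wedge\bigl(r_0(x_0dx_2-x_2dx_0)+r_1(x_0dx_3-x_3dx_0)\bigr)
\]
is a regular section of $\Omega^2_V\otimes A^2\otimes F^3$. The product $\sigma\wedge\theta$ is a section of the first line bundle. Since $R=k(r,t)$, by the proof of \ref{one form} it is generically a nonzero multiple of $dr\wedge dt\wedge dz$. This form is not zero because $M$ is separable over $K=k(r,t,z)$.

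For the second line bundle take $x_0/r_0^q=x_1/r_1^q$, which is regular because $r_0$ and $r_1$ have no common zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $y\colon V\arr X$ induces the inclusion $L\subseteq M$ on function fields. Since $L$ is algebraically closed in $M$ and $X$ is normal, the Stein factorization shows that $y$ is a fibration. Its generic fiber $C$ is a regular projective curve over $L$ with function field $M$. The restriction of $\omega_V$ to $C$ is the canonical sheaf $\omega_C$, and the restriction of $B$ is trivial. Moreover $\deg A_{|C}>0$, because $L(x)$ is transcendental over $L$ by \ref{fiber}, so that $x\colon C\arr X_L$ is not constant.

The sections in \ref{effective} do not vanish at the generic point of $V$, which is also the generic point of $C$. Thus $\deg A_{|C}\geq q\deg F_{|C}$ and
\[
\deg\omega_C\ \geq\ (q-3)\deg A_{|C}-3\deg F_{|C}\ \geq\ \Bigl(q-3-\frac3q\Bigr)\deg A_{|C}.
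\]
The last term is positive for $q\geq4$.
\end{proof}

\begin{cor}\label{all dimensions}
For all $2\leq m<n$ there is a fibration $W\arr Y$ of smooth projective varieties over $k$, of dimensions $n$ and $m$, such that $\omega_Y$ and $\omega_{W_\eta}$ are ample and $\kappa(W)=-\infty$.
\end{cor}
\begin{proof}
Let $V\arr X$ be given by \ref{main} for $M=k(t_1,t_2,t_3)$ and some $q\geq4$, with generic fiber $C$. Let $D$ be a smooth projective curve of genus at least $2$ and consider
\[
W=V\times D^{m-2}\times D^{n-m-1}\arr Y=X\times D^{m-2}.
\]
The variety $W$ is ruled, so $\kappa(W)=-\infty$. The generic fiber is the product of the base changes of $C$ and of $D^{n-m-1}$ to $k(Y)$, so its canonical sheaf is ample.
\end{proof}

\begin{ex}\label{abelian}
Apply \ref{main} to the function field of an abelian threefold $J$. Then $\kappa(V)=0$ and $\kappa(X)=2$. The geometric generic fiber of $V\arr X$ is irreducible, and it is not reduced because $M/L$ is not separable. Let $\Gamma$ be the normalization of its reduction. The birational map from $V$ to $J$ induces a nonconstant map $\Gamma\arr J_{\overline L}$, so $\Gamma$ has positive genus. Hence also $\kappa(V)<\kappa(X)+\kappa(\Gamma)$.
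\end{ex}

\section{Restrictions on the base}

In this section we give necessary conditions for a surface to play the role of $X$ in Theorem \ref{II}. The argument for torsors over the projective line is due to Nori \cite{No}.

\begin{thm}\label{restrictions}
Let $Y$ be a smooth projective surface such that $L=k(Y)$ is algebraically closed in $K=k(t_1,\dots,t_N)$. Then:
\begin{enumerate}
\item all torsors over $Y$ under finite $k$-group schemes are trivial, and $\Hl^1(Y,\sO_Y)=0$;
\item $\Hl^0(Y,\Sym^j\Omega_Y)=0$ for all $j>0$.
\end{enumerate}
\end{thm}

We denote by $f\colon U\arr Y$ the map induced by $L\subseteq K$, where $U\subseteq\PP^N$ is open and its complement has codimension at least $2$.

\begin{proof}[Proof of Theorem \ref{restrictions}, (1)]
Let $P\arr Y$ be a torsor under a finite group scheme of order $h$, and fix $o\in U(k)$. The generic line through $o$ is a projective line $\PP^1_E$ over $E=k(\PP^{N-1})$, which maps to $U$ and has function field $K$. Write the pullback of $P$ to $\PP^1_E$ as $\Spec\sE$. The torsor condition gives $\sE\otimes\sE\simeq\sE^{\oplus h}$. Comparing the largest and the smallest degrees in the splittings of the two sides, we see that the vector bundle $\sE$ is trivial. So $\Spec\sE=\PP^1_E\times_E\Spec \Hl^0(\sE)$. The fiber over $o$ has an $E$-point because $k$ is algebraically closed, and hence $\Spec\sE\arr\PP^1_E$ has a section.

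It follows that the finite $L$-scheme $P_L$ has a $K$-point. This is an $L$-point, because $L$ is algebraically closed in $K$. Its closure in $P$ is finite and birational over the normal variety $Y$, so it is a section of $P\arr Y$.

If $\Hl^1(Y,\sO_Y)\neq0$, then Frobenius either kills or fixes a nonzero class. Such a class comes from a nontrivial torsor under $\alpha_p$ or $\Z/p\Z$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{restrictions}, (2)]
Let $\rho\colon\Omega_L\otimes_LK\arr\Omega_K$ be the natural map. Since $K^p\cap L=L^p$ we have $\rho(dg)\neq0$ for all $g\in L\setminus L^p$. Let $a,b$ be a $p$-basis of $L$ and suppose that $s$ is a nonzero section of $\Sym^j\Omega_Y$. Write $s=Q(da,db)$, where $Q$ is a nonzero homogeneous polynomial over $L$.

The restriction of $\Omega_{\PP^N}$ to a line is a sum of line bundles of negative degree, and $U$ is covered by complete lines. So $f^*s=0$. In particular $\rho$ is not injective, and thus $\rho(db)=c\,\rho(da)$ for some $c\in K$. Then $Q(1,c)=0$, which implies $c\in L$.

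Complete $a$ to a $p$-basis of $K$ and let $\partial$ be the partial derivative with respect to $a$, so that $\partial^p=0$. From $\partial a=1$ and $\partial b=c$ we see that $\partial$ restricts to a nonzero derivation of $L$. Its kernel is a subfield of index $p$, while $[L:L^p]=p^2$. So there exists $g\in L\setminus L^p$ with $\partial g=0$. The image of $\rho$ is generated by $\rho(da)$, and therefore $\rho(dg)=(\partial g)\,\rho(da)=0$, a contradiction.
\end{proof}

\end{document}
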